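# Polynomial Bounds for the Generalized Poincaré Conjecture and the h-Cobordism Theorem.

Claude

*Autonomous unpublished manuscript*

This paper is about the cost of exhibiting a homeomorphism that is known to exist. Two PL homeomorphic closed combinatorial n-manifolds K and K′ are connected by bistellar moves [P], each of which replaces a part of ∂Δⁿ⁺¹ by the complementary part. Let d(K,K′) be the least number of moves needed. Novikov's theorem [VKF] implies that for n ≥ 5 no computable function of the size of a sphere K bounds d(K,∂Δⁿ⁺¹); see [N]. His construction hides a hard presentation of the trivial group inside K. Nabutovsky and Weinberger [NW] showed that the fundamental group is the only obstacle to decidability in these dimensions, since the homeomorphism problem is solvable for simply connected manifolds. They warned that their procedure could be very expensive, and it gives no explicit bound on the homeomorphism. Once one has paid for the fundamental group, what does the rest cost?

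Questions of this kind belong to Gromov's program of quantitative topology [G]. Lower bounds for d come from Tietze transformations [N, LN]. Upper bounds are known for the three-sphere [Mij] and for geometric triangulations of space forms [KP]. Nullcobordisms have been bounded almost linearly [CDMW, MW], but Manin and Weinberger [MW] single out the Poincaré conjecture as an ingredient whose complexity is hard to analyze. For high dimensional spheres we know of no earlier explicit upper bound, even when a proof of simple connectivity is supplied.

We will show that the rest costs only a polynomial. Let X be a finite simply connected complex. A maximal tree gives a presentation with one generator for each edge, whose relators are the edges of the tree and the boundaries of the triangles. A *proof of triviality* is a sequence of Tietze transformations of the following two kinds, at the end of which every generator is a relator:

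(i) adjoin a generator y and the relator y⁻¹w, where w is a word in earlier generators;

(ii) adjoin a relator freely equal to $(ur^{\pm1}u^{-1})(vs^{\pm1}v^{-1})$, where r and s are earlier relators or empty words.

Its length is the number of letters in the new relators and the conjugating words. Let τ(X) be the least length, over all trees and all proofs. Removing the cells of a van Kampen diagram one at a time shows that τ(X) is at most polynomial in the size of X and the filling areas of the generators.

**Theorem 1:** Fix n ≥ 6 and D. There is a constant c with the following properties, for combinatorial n-manifolds with N facets in which each vertex lies in at most D facets.

(a) If K is a homotopy sphere, then

$$d(K,\partial\Delta^{n+1})\le (N+\tau(K))^c\qquad\text{and}\qquad \tau(K)\le c\,\big(N+d(K,\partial\Delta^{n+1})\big).$$

(b) If W is a smoothable simply connected h-cobordism between K₀ and K₁, then

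$$d(K_0,K_1)\le \big(N+\tau(W)+\tau(K_0)+\tau(K_1)\big)^c .$$

Thus, up to polynomials, simplifying a sphere is exactly as hard as simplifying a presentation of its fundamental group.

One cannot prove this by counting the steps in Smale's argument [S, Mi]. Diagonalizing the boundary matrices can produce exponentially large entries, and each handle slide or cancellation distorts all the later attaching maps. Indeed, Theorem 2 below shows that every homeomorphism to the standard sphere may be exponentially distorted. We therefore write large chains in binary, with new handles for the digits, and perform all slides and Whitney moves in a bounded number of parallel rounds. Only the cancellations are done one after another, and their product structures are never composed. The last boundary matrix is removed by making the binary computation reversible.

The handle theory will be done smoothly, so we need a language for polynomial bounds. Let R be the sum of N and the numbers τ in the statement being proved. A number is *moderate* if it is at most a power of R, with exponent depending only on n and D (and, for derivatives, on their order). The letter M denotes a moderate number, not always the same one. Bounds on families of objects are uniform. Each construction below turns moderate data into moderate data, with a larger exponent. So we may perform boundedly many constructions in succession, or moderately many at once in disjoint places. We may not compose moderately many.

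A compact smooth manifold is *moderate* if it comes with moderately many charts, defined on balls or half-balls of radius 2, whose unit balls cover it and whose transition maps have moderate derivatives. It then has a metric, unique up to a moderate factor. It can be covered by small balls which fall into boundedly many disjoint families, and this gives an embedding in a Euclidean space of bounded dimension. We use the following terms.

- A smooth map is moderate if its derivatives are.
- An embedding f is moderate if, in addition, dist(fx,fy) ≥ min(1,dist(x,y))/M. This defines moderate diffeomorphisms and, through their tracks, moderate isotopies.
- A map from a complex with moderately many unit simplices is moderate if its Lipschitz constant is.
- In the smooth arguments, *disjoint* means at distance at least 1/M. *Transverse* means that wherever the two submanifolds come within 1/M of each other, their tangent spaces span, with moderate bounds.

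On a ball of radius 1/M a moderate map is as close as we need to its linearization. Hence the inverse function theorem, collars, tubular neighborhoods, cutoff functions and smoothing by convolution all give moderate results.

**Lemma 1:** Let P and Q, of dimensions p and q, be mapped moderately to a moderate m-manifold L.

(a) If p+q < m, a moderate isotopy of L makes P disjoint from Q.

(b) If p+q = m and both maps are moderate embeddings, a moderate isotopy makes them transverse.

(c) If P is a manifold and 2p < m, its map can be perturbed to a moderate embedding.

The changes can be made smaller than any given 1/M, and supported away from a set near which the conclusion already holds.

Choose boundedly many moderate vector fields ξᵢ that span every tangent space with moderate bounds. Put φₐ(x) = expₓ(Σaᵢξᵢ), with a in a ball of radius 1/M. For fixed x and y, the parameters with dist(φₐx,y) ≤ δ have measure at most Mδᵐ. The space P×Q has a δ-net with at most $M\delta^{-p-q}$ points. So in (a) the bad parameters have measure at most Mδ, and a good one exists with 1/δ moderate.

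For (b), the manifold {(a,x,y) : φₐx = y} has the same dimension as the parameter space. Cut it into cubes of side δ. A cube on which the Jacobian of the projection is somewhere less than δ projects into a slab of thickness Mδ². The δ²-neighborhoods of these slabs have total measure at most Mδ, and we choose a outside them.

For (c), embed P in a Euclidean space of bounded dimension and let a be an affine function of the point. Apply the count in (a) to the difference quotients, which are parametrized by a space of dimension 2p. For the relative statements, multiply by a cutoff function. QED

**Lemma 2:** (a) A moderate nullhomotopic loop in a fixed compact manifold with finite fundamental group bounds a moderate disc. A moderate vector bundle over a disc, or a trivial one of rank at least 3 over S², has a moderate framing.

(b) Two moderate tubular neighborhoods of a submanifold, whose normal framings are moderately homotopic, agree near it after a moderate ambient isotopy.

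(c) Given moderately many disjoint points in Sᵏ, k ≥ 2, any prescribed disjoint pairs of them can be joined by disjoint moderate arcs missing the other points.

For the first assertion, lift the loop to the compact universal cover and cut it into loops of bounded length. Over a disc use radial parallel transport. Over S² do this on both hemispheres and contract the clutching loop.

For (b), a cutoff at small radius replaces the transition map by its linearization along the submanifold. The linearization is the product of a shear, an orthogonal map and a positive definite map S of the normal spaces. The first two are undone by cutting off in the radius. The third is undone by $v\mapsto S^{\chi(|v|)}v$, where χ varies slowly as a function of log|v|. Since the logarithms of the eigenvalues of S are O(log R), this needs only a range of radii of moderate ratio.

For (c), project stereographically and rotate so that the first coordinates of the points are 1/M apart. One nonlinear shear moves the points to prescribed heights in the second coordinate, with all later coordinates zero. A second shear moves them onto that coordinate axis. Choose the heights so that paired points are adjacent, and join them by segments. QED

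A handle decomposition of an n-dimensional cobordism W is *moderate* if the handles are attached in boundedly many rounds, each along a moderate embedding of a disjoint union of copies of $S^{k-1}\times D^{n-k}$. Corners are rounded according to a fixed model. Up to moderate diffeomorphism, the result is unchanged by a moderate isotopy of the attaching maps, or by making their tubes thinner. By Lemma 1 we can order the handles by index and make attaching and belt spheres transverse. The boundary matrices then have moderate size and entries. We can turn the decomposition upside down. Given disjoint moderate k-discs in a level, we can create next to each a cancelling pair of indices k and k+1, with the k-handle attached along the boundary of the disc.

Suppose that all handles have index at least k. A moderate map of a complex of dimension less than k can be made disjoint from the cocores and then projected radially. So it deforms moderately into ∂₋W, keeping fixed the part already there. We call this *pushing*.

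Say that a connected moderate manifold is *tight* if every moderate loop in it bounds a moderate disc. Pushing loops down and discs up gives:

(∗) If all handles of V have indices between 2 and n−3, and ∂₋V is tight, then ∂₊V is tight.

Write X ≈ X′ if there is a moderately long chain of moderate manifolds from X to X′ in which consecutive terms are moderately diffeomorphic. For cobordisms the diffeomorphisms must respect the two ends, so W ≈ W′ implies ∂±W ≈ ∂±W′. A *long product* is a composite of moderately many cobordisms, each moderately diffeomorphic to a product. Removing the factors one at a time shows that a long product V satisfies V ≈ ∂₋V×I. For the same reason, the ≈-class of a cobordism is unchanged if we glue a long product to an end, or insert at some level a long product followed by its mirror image.

We next check that the three usual operations on handles can be performed in parallel.

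**Lemma 3:** Let 2 ≤ k ≤ n−3. Suppose that k-handles hᵢ and h′ⱼ are attached to a connected level, and let (mᵢⱼ) be a moderate integer matrix. A moderate isotopy of the attaching maps replaces each class hᵢ by hᵢ + Σⱼ mᵢⱼh′ⱼ.

Attach the h′ⱼ first. In the top of h′ⱼ take Σᵢ|mᵢⱼ| disjoint discs parallel to its core. Join the boundaries of |mᵢⱼ| of them to the attaching sphere of hᵢ by moderate arcs outside the handles h′ⱼ. By Lemma 1 we may take the arcs disjoint from each other and, except at their ends, from all the spheres and discs. Thicken each arc to a band, with the orientation required by the sign of mᵢⱼ. A tubular neighborhood of a band and its disc is a moderately embedded copy of the fixed model for a handle slide. These copies are disjoint, so all the slides together form one moderate isotopy. QED

**Lemma 4:** Let 2 ≤ k ≤ n−3. Suppose that W has no handles of index less than k and that ∂₋W is tight. If k = n−3, suppose also that there are no handles of index greater than k+1 and that ∂₊W is tight. After a moderate isotopy, each attaching sphere of a (k+1)-handle meets each belt sphere of a k-handle in points of one sign.

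Let L be the level between these handles. It has dimension m = n−1 ≥ 5. Let P and Q be the unions of the attaching spheres and of the belt spheres.

A moderate loop disjoint from P∪Q bounds a moderate disc disjoint from P∪Q. If P and Q both have codimension at least three, this follows from (∗) and Lemma 1. If k = 2, the complement of the tubes around Q is the complement of tubes around circles in ∂₋W. The loop contracts there by tightness and Lemma 1, and the disc can be moved off P. If k = n−3, argue in the same way from above.

Pair off points of opposite sign on the same two spheres. By Lemma 2(c), join each pair by an arc in P and an arc in Q, so as to obtain disjoint circles. We now follow the construction in [Mi, §6]. Using cutoffs, choose a moderate metric in which P and Q are totally geodesic near the arcs and orthogonal at their ends. Moving each circle a distance 1/M along a normal field sweeps out a collar with two corners, whose inner boundary is disjoint from P∪Q. Fill the inner boundaries as above. By Lemma 1 we obtain disjoint, moderately embedded Whitney discs.

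Exchange the names of P and Q, if necessary, so that dim Q ≥ 3, and put p = dim P. Along the boundary of each disc choose p−1 moderate fields normal to the disc, tangent to P along one arc and normal to Q along the other. The opposite signs make this possible. In a moderate framing of the normal bundle of the disc, the fields form a loop in the simply connected Stiefel manifold $V_{p-1}(\mathbb R^{m-2})$. By Lemma 2(a) they extend moderately over the disc, and their orthogonal complement has a moderate framing.

The exponential map, with the normal coordinates scaled by 1/M, now gives a moderate embedding of Whitney's fixed model. The models are disjoint, and we perform the model isotopy in all of them at once. QED

**Lemma 5:** Let V consist of k-handles x₁,…,xₛ and (k+1)-handles r₁,…,rₛ. Suppose that the attaching sphere of rⱼ meets the belt sphere of xⱼ transversely in one point, and is disjoint from the belt sphere of xᵢ for i > j. Then V is a long product. If it is also disjoint from the belt sphere of xᵢ for i < j, then V is moderately diffeomorphic to a product.

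Expand a thin tube about each belt sphere until it fills the top of its handle. This is a single moderate isotopy of the middle level. Now rⱼ misses xᵢ for i > j, so the handles can be attached in the order x₁, r₁, x₂, r₂, …. No attaching map is changed by this reordering. Hence the intermediate levels, and the cobordisms formed by the pairs (xⱼ,rⱼ), are uniformly moderate.

In one such cobordism the two spheres meet once. Apply Lemma 2(b) at the point of intersection, and reparametrize the spheres by moderate conformal maps. Thin tubes about the spheres then form the standard plumbing. The cobordism is a product away from the trace of the plumbing. Near the trace it is a fixed model, to which the cancellation theorem [Mi, Theorem 5.4] applies. So it is moderately diffeomorphic to a product. Under the last hypothesis the models for different j are disjoint and can be treated simultaneously. QED

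The next lemma is what keeps the matrices small. Call a square integer matrix *triangular* if, after permuting its rows and its columns, it is upper triangular with diagonal entries ±1. We use the standard fact [KB; Sch, Chapter 5] that an integer matrix can be put in Hermite normal form by polynomially many elementary column operations, with all entries having polynomially many digits. In particular, a solvable system Ax = z has an integer solution with polynomially many digits.

**Lemma 6:** Let A: ℤᵇ → ℤᵐ be surjective, with b, m and the entries moderate.

(a) There are integer matrices Z, T, U of moderate size and with moderate entries, such that ZT = AU, the matrix T is upper triangular with ones on the diagonal, and every standard basis vector is a column of Z.

(b) Mark one column of Z equal to each basis vector, and mark the corresponding rows of T. If b = m, then after replacing A by A⊕I, with I of moderate size, we can arrange that the rows of U and the unmarked rows of T form a triangular matrix.

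We need a list z₁,…,zₛ of moderate vectors, containing the standard basis, in which each term is a moderate integer combination of earlier terms and of columns of A. The terms are the columns of Z. The equations expressing them are the columns of the identity ZT = AU.

Let z be a moderate vector in the integer span of moderate vectors v₁,…,v_q. Write z = Σxₗvₗ with |xₗ| < 2ᴶ and J moderate. Let xₗ⁽ⁱ⁾ be $2^{i-J}x_l$ rounded towards zero, and put z⁽ⁱ⁾ = Σxₗ⁽ⁱ⁾vₗ. Then z⁽⁰⁾ = 0, z⁽ᴶ⁾ = z, and

$$z^{(i)}=2z^{(i-1)}+\sum_l \varepsilon_{il}v_l,\qquad \varepsilon_{il}\in\{0,\pm1\}.$$

Although the coefficients xₗ⁽ⁱ⁾ may be exponentially large, the vectors are not:

$$\|z^{(i)}-2^{i-J}z\|\le \sum_l\|v_l\| .$$

Call z⁽¹⁾,…,z⁽ᴶ⁾ the *binary chain* for z. The binary chains for the standard basis vectors, in terms of the columns of A, prove (a).

For (b), define an *exchange* to be the replacement of one vector v of a basis by ±v+u, where u is in the integer span of the other vectors.

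*Claim:* The columns of A⊕I can be changed into the standard basis by moderately many exchanges, through bases with moderate entries.

Choose J moderate so that all entries occurring in a reduction of A to the identity are less than 2ᴶ in absolute value. Let eⱼ be the original coordinate vectors and aⱼ = ΣᵢAᵢⱼeᵢ. Let the new coordinate vectors be $f_{j,l}$, for 1 ≤ j ≤ m and 0 ≤ l ≤ J. Write $f_j=f_{j,0}$ and a′ⱼ = ΣᵢAᵢⱼfᵢ. We start with the basis consisting of the aⱼ and the $f_{j,l}$.

First, for l = J, J−1,…,1, exchange $f_{j,l}$ for $g_{j,l}=f_{j,l}-2f_{j,l-1}$. Next make the following exchanges, each for all j:

$$f_j\to f_j+e_j,\qquad a_j\to -a_j+\sum_iA_{ij}(f_i+e_i)=a'_j,\qquad f_j+e_j\to e_j .$$

The first is permitted because the aⱼ span the eⱼ, and the last because the a′ⱼ span the fⱼ. The basis now consists of the eⱼ, the $g_{j,l}$ and the a′ⱼ.

Modulo the span of the g's we have $f_{j,l}=2^lf_j$. So every column in the reduction of A, regarded as a combination of the fⱼ, is congruent to a vector with entries 0 and ±1. Carry out the reduction on these representatives, using fⱼ to represent itself. Each elementary operation is a single exchange, however large its multiplier. This changes the a′ⱼ into the fⱼ. Finally exchange $g_{j,l}$ back for $f_{j,l}$, for l = 1,…,J. The claim follows.

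Now rename A⊕I as A and begin the list with its columns. For each exchange v → v′ = ±v+u, append the binary chain for u in terms of the *other* current basis vectors, and then append v′. Mark the terms forming the final basis.

To see that the resulting matrix is triangular, we repeatedly delete a row whose only remaining nonzero entry is ±1, together with the column of that entry. Each column of A is used only in its own initial equation, so the rows of U go first. Then treat the exchanges in chronological order. When we reach v → v′, all earlier equations have been deleted. The term v does not occur in the binary chain for u or in any later exchange. It therefore occurs only in the equation for v′, and we delete these two. Now the last term of the binary chain occurs only in its own equation. We delete these and continue backwards along the chain. This exhausts the equations and the unmarked rows. QED

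**Proposition:** Let W be an h-cobordism of dimension n ≥ 6 with a moderate handle decomposition. If W, ∂₋W and ∂₊W are tight, then W ≈ ∂₋W×I.

Let Lₖ be the level after the k-handles. We first remove the k-handles for k = 0 and then for k = 1. For each k-handle choose a moderate k-sphere in Lₖ which meets its belt sphere once and misses the other belt spheres. When k = 0 the second point of the sphere is taken in ∂₋W. When k = 1 the circle is closed up by a path in ∂₋W. By Lemma 1 these spheres are disjoint from each other and from the attaching spheres of the (k+1)-handles, so they lie in $L_{k+1}$.

There they bound disjoint moderate discs. This is because L₁ is connected, and because L₂ is tight (push discs in W into L₂) and has dimension at least five. Create a cancelling pair of indices k+1 and k+2 next to each disc. The new (k+1)-handles cancel the k-handles, by the last assertion of Lemma 5.

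Do the same from the other end. So far W has changed only by a moderate diffeomorphism, and now all indices lie between 2 and n−2.

The main step trades k-handles for (k+2)-handles. Suppose that the lowest index is k, where 2 ≤ k ≤ n−4. Let eᵢ be the k-handles, cₗ the (k+1)-handles, and A the boundary matrix between them. It is surjective, since H∗(W,∂₋W) = 0. Take Z, T, U from Lemma 6.

For each column zⱼ of Z create a trivial pair xⱼ, yⱼ of indices k, k+1, and a trivial pair rⱼ, wⱼ of indices k+1, k+2. Apply Lemma 3 twice: add zⱼ to xⱼ, and then add ΣᵢTᵢⱼyᵢ + ΣₗUₗⱼcₗ to rⱼ. Since ZT = AU, the new handles satisfy

$$\partial y_j=x_j-z_j,\qquad \partial r_j=\sum_iT_{ij}x_i,\qquad \partial w_j=r_j-\sum_iT_{ij}y_i-\sum_lU_{lj}c_l. \tag{1}$$

Apply Lemma 4, so that the geometric incidences between k-handles and (k+1)-handles equal the algebraic ones. Let j(i) be the marked index with $z_{j(i)}=e_i$. Then the ordered families

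$$x_1,\dots,x_s,\ e_1,\dots,e_m\qquad\text{and}\qquad r_1,\dots,r_s,\ y_{j(1)},\dots,y_{j(m)}$$

satisfy the hypothesis of Lemma 5. They form a long product at the bottom of W, and we remove it.

What remains is ≈ W. It has a moderate handle decomposition on the top level of the long product, with no handles of index less than k+1. Its attaching maps are the ones we already had, since we do not transport them through the product structure. Its lower end is tight by (∗), and its upper end is unchanged.

Turn W upside down, perform this step for k = 2,…,n−4, and turn it back. This is a bounded number of steps, and only handles of indices 2 and 3 remain. Their boundary matrix A is unimodular. Create trivial pairs to replace it by A⊕I, and perform the step once more, with k = 2, using Lemma 6(b).

The surviving 3-handles are the cₗ and the unmarked yᵢ. The 4-handles are the wⱼ. By (1), their boundary matrix is, up to sign, the triangular matrix of Lemma 6(b). Lemma 4 with k = 3, followed by Lemma 5, shows that this last cobordism is a long product. Since ≈ respects the ends, W ≈ ∂₋W×I. QED

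It is in arranging tightness that the fundamental group is paid for.

**Lemma 7:** Let X be a complex with moderately many simplices and with τ(X) moderate. Let f be a moderate map from its 2-skeleton to a closed connected moderate (n−1)-manifold L. Suppose that every moderate loop in L is moderately homotopic to the image of a moderate edge loop. Then there is a long product V, with a moderate handle decomposition, such that ∂₋V = L and both V and ∂₊V are tight.

Fix a shortest proof of triviality. The original generators are represented by moderate loops in L, and the original relators bound moderate discs.

For every step of type (i), attach an orientable 1-handle representing y. Then, for every such step, attach a 2-handle along a moderate circle representing y⁻¹w and running over the 1-handles exactly as that word prescribes. Lemma 1 makes these circles disjoint. By Lemma 5 the result is a long product. By pushing, its top level L′ contains moderate loops for all the generators, and moderate discs for the original relators and those of type (i).

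For every relator of type (ii), attach a 2-handle to L′ along a moderate circle representing it, again choosing the circles disjoint. The equation by which the relator was derived gives a moderate map of a sphere with at most three holes to L′. Fill the holes with the discs already found, or with parallel copies of the cores of the new handles. This gives a 2-sphere which runs once over the handle of the relator in question, and otherwise only over handles of earlier relators of type (ii).

Changing the framing of its own handle changes the value of w₂ on this sphere. So we can choose the framings, in the order of the proof, to make all these values zero. Move the spheres with holes off the attaching tubes. By Lemma 1 the resulting 2-spheres can then be made disjointly embedded in the new level, which has dimension at least five, without changing their intersections with the belt spheres. Their normal bundles are trivial, and have moderate framings by Lemma 2(a). Attach 3-handles along them. By Lemma 5 these 2-handles and 3-handles form a second long product.

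Let V be the union of the two. A moderate loop in V is moderately homotopic to a word of moderate length in the generators. Every generator is a relator, and so bounds a moderate disc in V. Thus V is tight. Seen from ∂₊V its handles have index at least n−3 ≥ 3, so pushing shows that ∂₊V is tight too. QED

It remains to pass between triangulations and smooth manifolds. Call a triangulation t: |X| → L *moderate* if X has moderately many simplices, t and t⁻¹ have moderate Lipschitz constants, and t is smooth on each simplex with moderate second derivatives. For the smoothing in the next lemma, compare the appendix of [MW].

**Lemma 8:** Let W be a smoothable combinatorial cobordism or closed manifold, with each vertex in at most D facets. It has a smoothing, a metric, a Morse function and a subdivision that is a smooth triangulation, all of which are chosen near each vertex from a finite list depending only on n and D. In particular W is moderate, the subdivision is a moderate triangulation, and there is a moderate handle decomposition.

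Color the vertices with boundedly many colors, so that vertices of the same color are far apart. Smooth neighborhoods of the dual cells one color at a time, keeping the property that the partial smoothing extends to W. By [HM], whether an extension over a cell has this property depends only on its concordance class relative to the part already smoothed. There are finitely many such classes, because the homotopy groups of PL/O are finite [KM]. So for each of the finitely many local situations we can fix in advance a finite list of extensions, and always choose from it.

The subdivision, the metric and the Morse function are then built color by color, each choice depending only on the local situation. The Morse function has boundedly many critical values and is uniformly nondegenerate. Its gradient flow therefore gives a handle decomposition in boundedly many rounds, with uniform bounds on the attaching maps. QED

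**Lemma 9:** Every moderate manifold has a moderate triangulation. Any two of these have isomorphic subdivisions with moderately many simplices.

This is Whitehead's argument [Mu, §§8–10], arranged in boundedly many rounds. Cover the manifold by coordinate balls and half-balls of radius 1/M, falling into boundedly many families, so that the tripled balls in each family are disjoint.

Suppose that two moderate triangulations have been perturbed and subdivided so that they agree on isomorphic subcomplexes covering a neighborhood of the balls in the first j families. Glue the two complexes along these subcomplexes, and let u be the resulting map to the manifold. Subdivide edgewise with mesh δ. This keeps the ratio of inradius to diameter of the simplices at least 1/M, independently of δ.

Over each doubled ball of the next family, replace u by its secant map in the coordinates of that ball, and interpolate with a cutoff function in the tripled ball. Round the images of the vertices to a rational grid whose mesh is much smaller than δ but still at least 1/M. The C¹ error is at most Mδ. For a suitable moderate 1/δ this is smaller than the lower Lipschitz bounds. So both maps are still moderate triangulations, and they still agree where they did. In a half-ball the boundary hyperplane is preserved.

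Over the new balls the two triangulations are now linear. Intersect their simplices, subdivide the resulting cells barycentrically, and extend to the neighboring simplices by coning. The number of simplices stays moderate. Each new vertex is obtained by solving a linear system of bounded size with rational coefficients of moderate height. So the new simplices are nondegenerate with moderate bounds, and the induction continues. The balls shrink by an arbitrarily small fraction at each round, which we allow for at the start.

For existence, suppose that a moderately embedded complex covers the balls of the first j families. Make it rational and linear near a coordinate cube about each ball of the next family. Subdivide so that it meets the cubes in subcomplexes, and take the union. The same estimates apply. QED

Write sd for barycentric subdivision. We use two published facts. If C is a subdivision of a convex polytope, then sd²C is shellable [AB, Theorem A]. A shellable ball of top dimension with f facets, lying in a closed manifold, can be changed into the cone on its boundary by f bistellar moves [L, Lemma 5.7]. The following argument is that of Kalelkar and Phanse [KP].

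**Lemma 10:** Let X be a closed combinatorial manifold in which the links of all simplices of positive dimension are shellable. If Y is a subdivision of X with moderately many simplices, then d(X,sd²Y) is moderate.

The complex sd²Y restricts to a shellable ball $B_\sigma$ on each simplex σ of X. Treat the simplices of positive dimension in order of decreasing dimension. When we reach σ, the join $B_\sigma*\mathrm{sd}(\mathrm{lk}\,\sigma)$ is a subcomplex. It is a shellable ball, and we replace it by the cone on its boundary. At the end we have sd X. The same procedure with $B_\sigma=\sigma$ leads from X to sd X. QED

Let X be a moderate triangulation of a closed manifold, or of a cobordism whose ends are spheres. Let X̂ be X with a cone attached to each end, if there are any. Apart from the cone points, every vertex of X̂ has a star that embeds linearly in Euclidean space as a neighborhood of the origin. To see this, differentiate the triangulation at the vertex, and at a boundary vertex send the cone point to the outward normal.

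Intersecting the resulting fan with a large cube shows that the star is a subcomplex of a subdivision of the cube. By [AB], all links in sd²X̂ are therefore shellable, except possibly those of the cone points. Lemma 10 does not use the links of vertices. Applying Lemmas 9 and 10 to each term of a chain, and adding the numbers of moves, we obtain:

(∗∗) If X and X′ are moderate triangulations of ≈-equivalent manifolds of this kind, then d(sd²X̂, sd²X̂′) is moderate.

We also have to reach such a triangulation from the given one. Let K be closed, with N facets and bounded vertex degrees. Some iterated derived subdivision of any PL sphere is polytopal [AI]. Applying this to the suspensions of the finitely many possible vertex links gives a bounded r for which all links in sdʳK are shellable.

The passage from K to sdʳK consists of O(N) stellar subdivisions with stars of bounded size. The proof of [L, Theorem 5.9] realizes each of them by bistellar moves within the star, and the number of moves is bounded in terms of the size of the star. Together with Lemma 10 this gives:

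(∗∗∗) If X̂ as above is a subdivision of K, then d(K,sd²X̂) is moderate.

We can now prove Theorem 1. Let W be as in (b). Smooth it by Lemma 8 and order its handles. Let L be the level after the 2-handles, dividing W into a lower part W₁ and an upper part W₂. Starting from L, both parts are built from handles of index at least three. So the 2-skeleton of W, and homotopies of loops, can be pushed into L. Lemma 7 therefore applies to L and gives a long product V. It also applies to the two ends of W, giving long products V₋ and V₊. With bars denoting mirror images, put

$$W^*=\overline V_-\cup W_1\cup V\cup\overline V\cup W_2\cup V_+ .$$

Then W* ≈ W, it has a moderate handle decomposition, and its ends are tight. The six pieces meet in connected levels. So a moderate loop in W* is moderately homotopic to a product of moderately many moderate loops, each lying in one piece. Those in W₁ and W₂ push into L and contract in V, and the other pieces are tight. Thus W* is tight, and the Proposition gives

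$$W\approx \partial_-W\times I .$$

In particular ∂₊W ≈ ∂₋W. By (∗∗) and (∗∗∗), d(K₀,K₁) is moderate. This proves (b).

For (a), we may assume that N is large, so that K has two disjoint facets. Remove their interiors to get an h-cobordism W with the same 2-skeleton as K. It is smoothable, since it is PL homeomorphic to Sⁿ⁻¹×I by Smale's theorem. Its ends are copies of ∂Δⁿ, and coning them off changes K by two moves. As above, W ≈ ∂₋W×I. The latter has a triangulation from a finite list, and coning off its ends gives one of finitely many PL spheres. The first inequality now follows from (∗∗) and (∗∗∗).

For the second inequality, follow a shortest sequence of moves from K to ∂Δⁿ⁺¹. Each move takes place on the boundary of an (n+1)-simplex. At a bounded cost per move we can define a generator [uv] for each new edge and derive the relator of each new triangle.

Now define a generator pᵥ for each vertex of the final complex, and derive [uv] = pᵤ⁻¹pᵥ for each of its edges. Go backwards through the moves. When a vertex v reappears, define pᵥ = pᵤ[uv] for one neighbor u. The equations for the other reappearing edges follow from triangles, again at bounded cost.

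On returning to K, the relators of the tree show that all its pᵥ are equal. Hence all the original generators are trivial, at a further cost O(N). The auxiliary generators are then shown to be trivial in the order of their definition, each at bounded cost. QED

**Remark 1:** We do not claim that the intermediate triangulations have bounded degree. The links of the cone points are the levels of the long products, and they may be large.

**Remark 2:** Part (b) includes five dimensional ends, but our proof of (a) does not cover the five-sphere. Nor have we proved a polynomial bound for triangulations of unbounded degree, or for an arbitrary simply connected manifold. For smoothable manifolds, (b) reduces the last problem to the construction of a small h-cobordism.

We turn to the size of the homeomorphism itself. For Riemannian homotopy spheres it turns out to be singly exponential.

**Theorem 2:** Fix n ≥ 6. There is a constant c with the following properties.

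(a) Let Σ be a Riemannian homotopy n-sphere with |sec| ≤ 1, injectivity radius at least 1 and volume v. Suppose that every closed curve of length ℓ bounds a disc of area at most aℓ. Then there is a homeomorphism from Σ to the unit sphere with bi-Lipschitz constant at most exp((2+v+a)ᶜ).

(b) There are such Σ, with v arbitrarily large and a ≤ vᶜ, for which every homeomorphism to the unit sphere has bi-Lipschitz constant at least exp(v/c).

By [BDG], Σ is uniformly bi-Lipschitz to a combinatorial manifold K with O(v) facets and with degrees bounded in terms of n. The generators of its presentation are loops of length O(v). Deforming their filling discs into the 2-skeleton gives diagrams with O(v(a+1)) cells. So τ(K) is polynomial in v+a, and by Theorem 1 so is d(K,∂Δⁿ⁺¹). Each move is realized by a homeomorphism whose bi-Lipschitz constant depends only on n. Composing these proves (a).

For (b) we use a telescope of maps of degree two, a device also used for lower bounds in [FK]. Let Tₛ be the mapping telescope of s copies of a map S² → S² of degree two, with the last sphere capped by a ball. It is a contractible 3-complex. Embed it in ℝⁿ⁺¹ periodically, apart from the cap, and let Kₛ be the boundary of a second derived neighborhood in a triangulation with finitely many local types. Then Kₛ has O(s) facets and bounded degrees.

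Loops contract in Tₛ with polynomial area. Since 2+3 < n+1, the contracting discs can be moved off Tₛ and into Kₛ. Thus Kₛ is a simply connected homology sphere. Smoothing it by Lemma 8 and rescaling by a constant gives Σ, with v comparable to s and a polynomial in s.

The first sphere of the telescope can likewise be moved into Kₛ, where it is a 2-cycle z of bounded mass. The retraction of the neighborhood onto Tₛ is uniformly Lipschitz. Every filling of z projects to a chain covering the cap 2ˢ times, and so has mass at least a constant times 2ˢ. On the other hand, a λ-bi-Lipschitz homeomorphism takes z to a cycle of mass O(λ²) in the unit sphere. This bounds a chain of mass O(λ²), whose preimage has mass O(λ⁵). Hence λ is at least a constant times $2^{s/5}$. QED

**Remark 3:** By Theorem 1 the spheres Kₛ are simplified by polynomially many moves, although no homeomorphism from them to the standard sphere has polynomial distortion. This is why the Proposition must give a chain of moderate diffeomorphisms rather than a single one.
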